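\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\setlist[enumerate]{label=(\arabic*),leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{D}
\DeclareMathOperator{\MI}{I}
\DeclareMathOperator{\Ent}{H}
\def\cD{\mathcal{D}}

\title{A Tight Doubly Logarithmic Bound on the Round Complexity of Minimum Spanning Tree in the Broadcast Congested Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that computing a minimum spanning tree of an $n$-vertex graph in the broadcast congested clique takes $\Theta(\log\log n)$ rounds when messages have $\Theta(\log^3 n)$ bits.
More generally, the randomized round complexity is $\Theta\bigl(\log(\log n/\log b)\bigr)$ for every message length $b$ from a sufficiently large multiple of $\log^3 n$ up to $\sqrt n$.
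To our knowledge, the best previous upper bound was $O(\log n/\log b)$, and no superconstant lower bound was known even for $b=\log n$.
Our lower bound also applies to $b=\log n$.
It therefore separates the broadcast model from the unicast congested clique, where a constant number of rounds suffices.

Both bounds use averaging and anchor arguments resembling those that Chen, Chen, and Yang recently used for sketching spectral sparsifiers.
Our algorithm represents most edges by paths through a random anchor set, and uses averaging to compress each vertex's star into the anchor to a few edges.
This lowers the arboricity of the remaining candidate edges from $\lambda$ to roughly $\lambda^{6/7}$ in five rounds.
Our lower bound hides a smaller instance among randomly labeled decoy edges, the heavier of which end in an anchor that communicates too little to cancel them.
\end{abstract}

\section{Introduction} \label{sec:intro}

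The minimum spanning tree (MST) problem has guided the study of the congested clique since the model was introduced.
In the \textit{unicast} version of the model, every vertex may send a different $O(\log n)$-bit message to every other vertex in each round.
The round complexity of MST in that version was reduced from $O(\log\log n)$~\cite{LPPP05} through~\cite{HPPSS15,GP16} to $O(1)$~\cite{JN18a}, even for deterministic algorithms~\cite{Now21}.
In the \textit{broadcast} version, a vertex must send the same message to everyone, and the problem has remained much less well understood.

We first define the model, which is also called the shared blackboard model or multi-round distributed sketching.
The input is an undirected graph on the vertex set $[n]$ with positive integer weights bounded by a fixed polynomial in $n$.
Each vertex knows its own label, the labels of its neighbors, and the weights of its incident edges.
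In every round, all vertices simultaneously broadcast $b$ bits each.
A message may depend on the sender's input, all earlier messages, and public random coins.
Local computation is unrestricted.
The output, a minimum spanning forest (MSF), must be determined by the messages and the public coins.

If weights are ignored, one round suffices.
The sketches of Ahn, Guha, and McGregor~\cite{AGM12} yield a spanning forest from $O(\log^3 n)$-bit messages, and Nelson and Yu~\cite{NY19} showed that this length is optimal.
Rounding the weights extends these sketches to approximate MST.
For exact MST, Bor\r{u}vka's algorithm takes $O(\log n)$ rounds with $b=O(\log n)$.
When $b\ge\log^2 n$, each vertex can announce its lightest edges to $\Omega(b/\log n)$ different components, which gives $O(\log n/\log b)$ rounds.
Montealegre and Todinca~\cite{MT16} obtained this tradeoff for deterministic spanning forests, and Jurdzi\'nski and Nowicki~\cite{JN18b} found spanning forests in $O(\log n/\log\log n)$ rounds with $b=O(\log n)$.
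We know of no better tradeoff for MST.
In dynamic streams, the corresponding tradeoff between passes and space is in fact optimal, as Assadi, Kol, and Zhang~\cite{AKZ24} proved.

Lower bounds in the broadcast model face two obstacles.
The usual reductions split the vertices between two parties~\cite{DKO14}, but two parties can compute an MST with $O(n\log n)$ bits, which is one round of communication when $b=\Theta(\log n)$.
Accordingly, the bounds of Pai and Pemmaraju~\cite{PP20} for connectivity are superconstant only for $b=o(\log n)$.
Direct arguments must account for the fact that both endpoints see an edge, so their messages can cancel.
Such arguments are known for maximal independent set and maximal matching~\cite{AKO20,AKZ22}.
For MST, cancellation is especially powerful, since it reveals an edge leaving any chosen set of vertices.

This leaves two questions for polylogarithmic message length: whether MST can be computed in a constant number of rounds, and whether one can do substantially better than Bor\r{u}vka's algorithm.

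\subsection{Our Results}

We answer both questions by determining the round complexity up to a constant factor.
Logarithms are to base two, and $n$ is assumed to be sufficiently large.

\begin{theorem} \label{thm:lower}
	Let $\log n\le b\le n$.
	Any protocol with $b$-bit messages that outputs an MST with probability at least $2/3$ on every connected $n$-vertex graph with weights in $[n]$ uses at least $\bigl\lfloor\log_5(\log n/\log b)\bigr\rfloor$ rounds.
\end{theorem}

\begin{theorem} \label{thm:upper}
	There is a constant $C$ such that, for $C\log^3 n\le b\le\sqrt n$, a protocol with $b$-bit messages outputs an MSF of any $n$-vertex graph with probability at least $1-1/n$ in $O\bigl(\log(\log n/\log b)\bigr)$ rounds.
\end{theorem}

For polylogarithmic $b\ge C\log^3 n$, the two theorems give $\Theta(\log\log n)$ rounds, an exponential improvement over the previous $O(\log n/\log\log n)$.
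Equivalently, the message length needed for $r$ rounds is $n^{2^{-\Theta(r)}}$ rather than $n^{\Theta(1/r)}$, until it becomes polylogarithmic.

The bounds do not depend on the details of the model.
Theorem~\ref{thm:lower} holds for distinct weights at most $n^3$, since ties can be broken by labels.
It also holds, up to an additive constant, if each vertex only has to learn its own tree edges, because the tree can then be announced by Lemma~\ref{lem:publish}.
The public coins in Theorem~\ref{thm:upper} can be replaced by an $O(\log n)$-bit seed broadcast by one vertex~\cite{New91}.

\paragraph{Connection to other models.}
For $b=O(\log n)$, Theorem~\ref{thm:lower} gives an $\Omega(\log\log n)$ lower bound, in contrast with the constant-round unicast algorithms.
Theorem~\ref{thm:upper} gives a contrast in the other direction, since dynamic streaming algorithms with nearly linear space need $\Omega(\log n/\log\log n)$ passes~\cite{AKZ24}.
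Our algorithm does need messages of $\Theta(\log^3 n)$ bits.
For $b=O(\log n)$, we leave open where the complexity lies between $\Omega(\log\log n)$ and $O(\log n)$.

\section{Technical Overview} \label{sec:overview}

A related argument is the lower bound of Chen, Chen, and Yang~\cite{CCY26} for linear sketches of spectral sparsifiers.
It rests on an averaging principle: leverage scores sum to the rank, so in a large randomly labeled family of columns, a typical column is explained by the others.
They apply this principle to a random \emph{anchor} set of vertices.
A typical edge is represented by the anchor and the two stars from its endpoints into the anchor, and a typical star contributes few dimensions beyond the anchor itself.
We use the averaging principle with the rank of an edge set for the upper bound, which resembles this scheme, and with information in place of rank for the lower bound.

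\paragraph{The hard distributions.}
Suppose that a distribution on $m$-vertex graphs is hard for $j-1$ rounds.
We divide the weight range into $K\gg mb$ consecutive windows and place a sample $X$ in a random window $t$.
In every other window, each vertex of $X$ receives decoy edges distributed exactly like its real edges.
The lighter decoys lead to private leaves, and the heavier ones lead to anchor vertices.
Neither kind changes which edges of $X$ belong to the MSF.
After random labeling, a vertex of $X$ cannot tell which window is real.
Averaging over $t$ then shows that its first message carries at most $b/K$ bits about its real edges, even if all lighter decoys are known.

\paragraph{Removing the anchor.}
This argument needs the heavier decoys to remain unknown, but the anchor vertices see them and may describe them in any round.
We therefore let many independent copies share one anchor.
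Its total communication is then negligible per copy, and a single copy can simulate it with public coins.
The construction raises the number of vertices to a constant power and gains one round.

\paragraph{Covering edges through an anchor.}
Our algorithm publishes edges, and discards an edge once published edges of no greater weight connect its endpoints.
We measure progress by the arboricity of the remaining graph.
Publishing a uniform sample reduces it only by a factor of about $b$ per round.

To do better, suppose that the maximum degree is $\Delta$, and let $T$ be a subgraph with minimum degree $\mu$.
A random anchor set of density about $1/\mu$ contains a light $T$-neighbor of most vertices of $T$.
If these edges were published, $T$ would be contracted onto a $1/\mu$ fraction of its vertices.
Its rank would drop by the same factor, and a uniform sample of rate $1/\Delta$ would cover most of its edges.
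However, a vertex has about $g=\Delta/\mu$ edges into the anchor.
It cannot publish all of them, and it does not know which ones belong to $T$.

\paragraph{Compressing the stars.}
We regard two edges $vx,vy$ of a star as a virtual edge $xy$, which we call a \emph{wedge}.
Each vertex publishes a few random wedges.
By averaging, the wedges that remain uncovered have arboricity about $g^2$.
We partition the anchor into $O(\log n)$ levels so that each anchor vertex has only about $g^2$ uncovered wedges within its own level.
Now each vertex publishes just its lightest edge into each level.
This covers all but about $g^2$ of the star edges at any anchor vertex, which is enough when $\mu$ is slightly larger than $\Delta^{3/4}$.
A variant of the same step reduces graphs of bounded arboricity to graphs of bounded degree.

\paragraph{Comparison with earlier proofs.}
The anchor decomposition in~\cite{CCY26} is an analytic device, and it bounds only the expected total dimension of the compressed stars.
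Here the vertices must compute the decomposition themselves, every star must be compressed, and the representing paths must respect the order of the weights.
Wedges and levels serve these purposes.
For edge sets, the averaging principle is the sampling lemma of Karger, Klein, and Tarjan~\cite{KKT95}.
Our levels are a sampled form of the partition of Barenboim and Elkin~\cite{BE10}.

The lower bound is a round elimination argument~\cite{MNSW98,SV08}, and its nested windows follow the standard hard instances for the greater-than problem.
A related search for the lightest edge underlies~\cite{AKZ24}.
Sharing a few vertices among many copies to limit cancellation comes from~\cite{AKO20,AKZ22}.
What is specific to our construction is the combination of leaves and anchor vertices, which keeps a vertex from recognizing its own relevant edges.

\paragraph{Paper organization.}
Section~\ref{sec:prelim} states the averaging lemma and the other tools we use.
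Section~\ref{sec:lower} builds the hard distributions and proves Theorem~\ref{thm:lower}.
Section~\ref{sec:upper} develops star compression and the anchor step, and proves Theorem~\ref{thm:upper}.

\section{Preliminaries} \label{sec:prelim}

\paragraph{Basic notation.}
We set $\ell\coloneqq\lceil\log n\rceil$ and $L\coloneqq C_0\ell$ for a sufficiently large integer constant $C_0$.
``With high probability'' means with probability $1-O(n^{-10})$.
A multigraph is \emph{$a$-sparse} if every vertex set $U$ spans at most $a|U|$ edges.
A \emph{sample of rate $p$} keeps each element independently with probability $p$.
A set of edges is \emph{known locally} if every vertex knows which of its incident edges belong to the set.
To \emph{publish} an edge is to make its endpoints and weight known to everyone.

\subsection{Covered Edges and Averaging}

Let $F$ be a weighted multigraph.
A weighted pair $e=xy$ is \emph{covered} by $F$ if $F$ contains an $x$--$y$ path all of whose edges have weight at most $w(e)$.
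Otherwise $e$ is \emph{open}.
Loops and edges of $F$ are covered, and enlarging $F$ preserves covering.
If $G$ has distinct weights and $F\subseteq G$ covers every edge of $G$, then $F$ and $G$ have the same MSF, since each edge outside $F$ is the heaviest edge on a cycle.

The following is the sampling lemma of~\cite{KKT95}, applied to every vertex set.

\begin{lemma}[Averaging] \label{lem:averaging}
	Let $Q$ be a weighted multigraph on $[n]$, and let $F$ be a sample of $Q$ of rate $p$.
	For each vertex set $U$, the expected number of open edges of $Q$ inside $U$ is at most $|U|/p$.
	With high probability, the open edges of $Q$ form an $(L/p)$-sparse multigraph.
\end{lemma}

\begin{proof}
	Scan the edges inside $U$ in nondecreasing order of weight, starting with an empty forest.
	When an edge joins two different trees, \emph{test} it by revealing whether it was sampled, and add it to the forest if so.
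	Every open edge is tested.
	Each test succeeds with probability $p$, and there are fewer than $|U|$ successes.
	Hence the expected number of tests is at most $|U|/p$.
	By the Chernoff bound, more than $L|U|/p$ tests occur with probability at most $e^{-L|U|/8}$.
	There are at most $n^k$ sets of size $k$, so a union bound finishes the proof.
\end{proof}

We also use the one-round reconstruction of sparse graphs from~\cite{BMNRST11,MT16}.

\begin{lemma} \label{lem:publish}
	For $a\ge1$, a locally known $a$-sparse subgraph can be published in one round with $O(a\log n)$-bit messages.
	If a locally known subgraph is $\lambda$-sparse and $L\le a\le\lambda$, then a sample of it of rate $a/\lambda$ can be published in the same way with high probability.
\end{lemma}

\begin{proof}
	Let $d\coloneqq\lceil2a\rceil$, and work modulo a prime of size $n^{O(1)}$ that exceeds $n$ and all weights.
	Vertex $v$ sends its degree in the subgraph and the sums $\sum_x w(vx)\,x^j$ over its neighbors $x$, for $0\le j<2d$.
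	Any $2d$ columns of the underlying Vandermonde matrix are independent, so these values determine the edges at $v$ if there are at most $d$ of them.
	While some edges are unknown, sparsity provides a vertex with between $1$ and $d$ unknown edges.
	We recover these edges, subtract them from the messages of both endpoints, and repeat.

	For the second statement, draw the sample with public coins, so that it is known locally.
	It has more than $2a|U|$ edges inside a fixed set $U$ with probability at most $e^{-a|U|/3}$.
	By a union bound it is $2a$-sparse with high probability.
\end{proof}

\subsection{Information and Statistical Distance}

We write $\Ent$, $\MI$, $\KL$, and $\TV$ for entropy, mutual information, Kullback--Leibler divergence, and total variation distance.
We use the chain rules, the data processing inequality, and Pinsker's inequality in the form $\TV(\rho,\nu)\le\sqrt{\KL(\rho\,\|\,\nu)}$.
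We also use that, for a distribution $\rho$ with marginals $\rho_1,\dots,\rho_N$,
\begin{align} \label{eqn:superadditive}
	\sum_{i=1}^N\KL(\rho_i\,\|\,\nu_i)\le\KL\Bigl(\rho\,\Big\|\,\bigotimes_{i=1}^N\nu_i\Bigr).
\end{align}
This follows from subadditivity of entropy.

\section{Lower Bound on the Number of Rounds} \label{sec:lower}

Theorem~\ref{thm:lower} follows by iterating the next lemma.
In this section weights need not be distinct, and a protocol succeeds if it outputs any MSF.

\begin{lemma}[Round elimination] \label{lem:elimination}
	Let $r,b\ge1$ and $m\ge2$ be integers, and let $\cD$ be a distribution on graphs with vertex set $[m]$ and weights in $[m]$.
	There is a distribution $\cD'$ on graphs with vertex set $[m']$ and weights in $[m']$, where
	\begin{align*}
		m\le m'\le3\cdot400^3\,r^8b^3m^5,
	\end{align*}
	with the following property.
	If $1\le j\le r$ and a $j$-round protocol with $b$-bit messages succeeds on $\cD'$ with probability $\sigma$, then some $(j-1)$-round protocol with $b$-bit messages succeeds on $\cD$ with probability at least $\sigma-1/(10r)$.
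\end{lemma}

\subsection{The Hard Distributions}

Set
\begin{align*}
	\delta\coloneqq\frac1{20r},\qquad K\coloneqq\frac{bm}{\delta^2},\qquad N\coloneqq\frac{r^2bKm}{\delta^2}.
\end{align*}
For a graph $X$ on $[m]$, the \emph{row} $X_u$ lists the weight of $uv$ for each $v\ne u$, with the value $\infty$ for an absent edge.
Let $\cD_u$ be the distribution of $X_u$ when $X\sim\cD$.

We start from a template with three kinds of vertices.
There are \emph{anchor vertices} $a_{s,v}$ for $s\in[K]$ and $v\in[m]$.
Each \emph{copy} $i\in[N]$ has \emph{core vertices} $(i,u)$ for $u\in[m]$, and \emph{leaves} $(i,u,s,v)$ for $u,v\in[m]$ and $s\in[K]$.
The number of vertices is $m'\coloneqq Km+Nm+NKm^2\le3NKm^2$, which gives the bound in Lemma~\ref{lem:elimination}.

Independently for each copy $i$, sample a graph $X^i\sim\cD$ and a uniform window $t_i\in[K]$.
For each $u\in[m]$, set $Y^i_{u,t_i}\coloneqq X^i_u$, and draw independent rows $Y^i_{u,s}\sim\cD_u$ for all $s\ne t_i$.
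Whenever the entry $Y^i_{u,s}(v)$ is finite, place an edge of weight $(s-1)m+Y^i_{u,s}(v)$ between $(i,u)$ and
\begin{align} \label{eqn:endpoint}
	\begin{cases}
		\text{the leaf }(i,u,s,v), & s<t_i,\\
		\text{the core vertex }(i,v), & s=t_i,\\
		\text{the anchor vertex }a_{s,v}, & s>t_i.
	\end{cases}
\end{align}
In the middle case, both endpoints describe the same edge, and we place it once.
The graph is simple, and its weights are at most $Km\le m'$.
Finally, label the template by a uniformly random bijection $\pi$ onto $[m']$.
This defines $\cD'$.

\begin{lemma} \label{lem:restriction}
	For every $i$, any MSF of the constructed graph induces an MSF of $X^i$ on the core vertices of copy $i$.
\end{lemma}

\begin{proof}
	The edges of weight at most $t_im$ in an MSF form an MSF of the subgraph of all edges of weight at most $t_im$.
	No edge of this subgraph leaves copy $i$.
	Within the copy, the subgraph consists of $X^i$, with all weights shifted by the same amount, together with pendant edges.
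\end{proof}

Fix a $j$-round protocol with success probability $\sigma$ on $\cD'$.
By averaging over its coins, we may take it to be deterministic.
Let $P$ consist of $\pi$, all windows $t_i$, and all \emph{light rows} $Y^i_{u,s}$ with $s<t_i$.
Let $Z_i$ consist of $X^i$ and the \emph{heavy rows} $Y^i_{u,s}$ with $s>t_i$.
Given $P$, the variables $Z_1,\dots,Z_N$ are independent.
The input of a leaf is determined by $P$, and the inputs of the core vertices of copy $i$ are determined by $P$ and $Z_i$.
Only the anchor vertices see more than one $Z_i$.
Write $\Pi_{\le k}$ for the messages of the first $k$ rounds, and $\Pi\coloneqq\Pi_{\le j}$.

\subsection{Removing the Anchor}

The \emph{single-copy experiment} chooses a uniform $i\in[N]$ and samples $P$ and $Z_i$.
In round $k$, the core vertices of copy $i$ follow the protocol and send a tuple of messages $M_k$.
All other messages of that round are then drawn with fresh coins from their conditional distribution in the real execution given $P$, $\Pi_{\le k-1}$, and $M_k$.
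They are chosen arbitrarily if this conditioning has probability zero.

\begin{lemma} \label{lem:single-copy}
	The distributions of $(i,P,Z_i,\Pi)$ in the real execution, with an independent uniform $i$, and in the single-copy experiment are within total variation distance $\delta$.
\end{lemma}

\begin{proof}
	Condition on $P$ throughout.
	For a transcript $\tau$ of the first $k$ rounds, let $A_i(\tau)$ be the event that the core vertices of copy $i$ send their messages in $\tau$ when shown the preceding rounds of $\tau$.
	This event depends only on $Z_i$.
	Let $\nu_i^k$ be the distribution of $Z_i$ conditioned on $A_i(\tau)$.
	Let $\rho^k$ be the real distribution of $(Z_1,\dots,Z_N)$ given $\Pi_{\le k}=\tau$, with marginals $\rho_i^k$.

	The distribution $\rho^k$ is obtained from $\bigotimes_i\nu_i^k$ by further conditioning on the anchor messages in $\tau$.
	Let $\gamma(\tau)$ be the probability of this last event under $\bigotimes_i\nu_i^k$.
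	Then $\KL\bigl(\rho^k\,\|\,\bigotimes_i\nu_i^k\bigr)=\log(1/\gamma(\tau))$.
	For every transcript that can occur, we also have $\Pr\{\Pi_{\le k}=\tau\}=\gamma(\tau)\Pr\{\bigcap_iA_i(\tau)\}$.
	Summing over these transcripts gives
	\begin{align*}
		\E\Bigl[\frac1{\gamma(\Pi_{\le k})}\Bigr]=\sum_\tau\Pr\Bigl\{\bigcap_iA_i(\tau)\Bigr\}\le2^{kbKm}.
	\end{align*}
	The inequality holds because, once $Z_1,\dots,Z_N$ are fixed, the $kbKm$ bits sent by the anchor determine at most one transcript that is consistent with all other vertices.
	Jensen's inequality and \eqref{eqn:superadditive} now yield
	\begin{align} \label{eqn:anchor-average}
		\frac1N\sum_{i=1}^N\E\bigl[\KL(\rho_i^k\,\|\,\nu_i^k)\bigr]\le\frac{rbKm}{N}\qquad\text{for }1\le k\le j.
	\end{align}

	In the single-copy experiment, the distribution of $Z_i$ given $\Pi_{\le k}$ is exactly $\nu_i^k$, because the other messages are generated without looking at $Z_i$.
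	We bound the divergence of the real execution from this experiment by the chain rule.
	In each round we reveal $M_k$ and then the other messages, and at the end we reveal $Z_i$.
	The other messages contribute zero by construction.
	By data processing, $M_k$ contributes at most $\E[\KL(\rho_i^{k-1}\,\|\,\nu_i^{k-1})]$, which is zero for $k=1$.
	The last step contributes $\E[\KL(\rho_i^j\,\|\,\nu_i^j)]$.
	Averaging over $i$ and $P$ and applying \eqref{eqn:anchor-average}, the divergence is at most $r^2bKm/N=\delta^2$.
	Pinsker's inequality completes the proof.
\end{proof}

\subsection{Eliminating the First Round}

Fix a copy $i$, and omit it from the notation for rows and windows.
Let $M=(M^u)_{u\in[m]}$ be the first-round messages of its core vertices.
The next lemma is where the random labeling is used.

\begin{lemma} \label{lem:first-round}
	We have $\MI(X;M\mid P)\le\delta^2$.
\end{lemma}

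\begin{proof}
	Given $P$ and $X$, the messages $M^u$ are independent, since different core vertices have independent heavy rows.
	Moreover, the conditional distribution of $M^u$ depends on $X$ only through $X_u$.
	Therefore,
	\begin{align*}
		\MI(X;M\mid P)=\Ent(M\mid P)-\sum_u\Ent(M^u\mid P,X_u)\le\sum_u\MI(X_u;M^u\mid P).
	\end{align*}

	Fix $u$.
	Let $\Lambda$ list the label of $(i,u)$, followed by the labels of the endpoints in \eqref{eqn:endpoint} for all $s\in[K]$ and $v\ne u$, whether or not the corresponding edges are present.
	For every value of $t$, these are the labels of distinct template vertices, so $\Lambda$ is a uniform list of distinct labels.
	Also, for every value of $t$, the rows $Y_{u,1},\dots,Y_{u,K}$ are independent samples from $\cD_u$, independent of $\pi$.
	Thus $t$ is independent of $(\Lambda,Y_{u,1},\dots,Y_{u,K})$, and this tuple determines $M^u$ by a rule that does not involve $t$.
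	The rest of $P$ is independent of $(Y_{u,s})_{s\ge t}$ given $t$, $\Lambda$, and $(Y_{u,s})_{s<t}$.
	Averaging over $t$ and using the chain rule, we obtain
	\begin{align*}
		\MI(X_u;M^u\mid P)=\frac1K\sum_{s=1}^K\MI\bigl(Y_{u,s};M^u\mid\Lambda,Y_{u,1},\dots,Y_{u,s-1}\bigr)\le\frac{\Ent(M^u)}K\le\frac bK.
	\end{align*}
	Summing over $u$ gives $bm/K=\delta^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:elimination}]
	We describe a protocol for an input $X\sim\cD$.
	Public coins choose $i$ and $P$, and draw $M$ from its conditional distribution given $(i,P)$.
	Vertex $u$ plays the core vertex $(i,u)$, with $X_u$ as its row in window $t_i$.
	It privately draws its heavy rows from their conditional distribution given $(i,P,X_u,M^u)$, or arbitrarily if this conditioning has probability zero.
	The vertices then run the single-copy experiment with $M_1\coloneqq M$, using public coins for all messages from outside the core of copy $i$.
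	Only rounds $2,\dots,j$ require communication.
	The output is the forest determined by the simulated transcript, restricted to the core of copy $i$.

	In the single-copy experiment, the heavy rows of different core vertices are independent given $(i,P,X^i,M)$, with exactly the distributions used above.
	Thus the new protocol and the experiment apply the same random procedure to $(i,P,X,M)$.
	They differ only in that the new protocol makes $X$ and $M$ independent given $(i,P)$.
	By Lemma~\ref{lem:first-round} and Pinsker's inequality, this changes the distribution by at most $\delta$ in total variation.

	By Lemma~\ref{lem:restriction}, the real execution yields an MSF of $X^i$ with probability at least $\sigma$.
	This event is determined by $(i,P,Z_i,\Pi)$.
	By Lemma~\ref{lem:single-copy}, the new protocol therefore succeeds with probability at least $\sigma-2\delta=\sigma-1/(10r)$.
	Its private coins can be fixed by averaging.
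\end{proof}

\subsection{Proving the Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
	Let $r\coloneqq\lfloor\log_5(\log n/\log b)\rfloor-1$.
	At least one round is always necessary, so we may assume $r\ge1$.
	Let $\cD_0$ be the distribution on $n_0=2$ vertices in which an edge of weight one is present with probability $1/2$.
	No zero-round protocol succeeds on $\cD_0$ with probability above $1/2$.
	For $1\le j\le r$, obtain a distribution $\cD_j$ on $n_j$ vertices by applying Lemma~\ref{lem:elimination} to $\cD_{j-1}$.
	Then every $r$-round protocol succeeds on $\cD_r$ with probability at most $1/2+1/10<2/3$.

	Since $r\le\log\log n$ and $b\ge\log n$, we have $3\cdot400^3r^8\le b$ for large $n$.
	Hence $bn_j\le(bn_{j-1})^5$, and
	\begin{align*}
		n_r\le(2b)^{5^r}\le b^{2\cdot5^r}\le n^{2/5}.
	\end{align*}
	Pad a graph from $\cD_r$ to $n$ vertices, and join the last vertex to all others by edges of weight $n$.
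	The result is connected, and each of its MSTs induces an MSF of the original graph.
	The added vertices have fixed inputs, so everyone can simulate them.
	An $r$-round protocol as in the theorem would thus succeed on $\cD_r$ with probability at least $2/3$, a contradiction.
\end{proof}

\section{Upper Bound on the Number of Rounds} \label{sec:upper}

We now break ties by labels, so that all weights are distinct.
Unless stated otherwise, ``open'' and ``covered'' refer to the set of edges published so far.
The open edges are always known locally.
Our goal is to cover every edge, and the main step is the following lemma.

\begin{lemma}[One phase] \label{lem:phase}
	Suppose that the open edges form a $\lambda$-sparse graph, where $\lambda\ge L^{30}$.
	In five rounds with $O(\log^3n)$-bit messages, the vertices can publish edges so that, with probability $1-O(n^{-9})$, the open edges form a $\lambda^{13/14}$-sparse graph.
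\end{lemma}

All message lengths below hold with high probability.
A message that would exceed its bound is truncated, and we count this as a failure.

\subsection{Computing Levels from Samples}

\begin{lemma} \label{lem:levels}
	Let $Q$ be a loopless $a$-sparse multigraph on $[n]$, where $a\ge L$.
	From $\ell$ independent samples of $Q$ of rate $L/a$, one can compute levels $\phi\colon[n]\to[\ell]$ such that, with high probability, every vertex $x$ has at most $16a$ edges of $Q$ to vertices $y$ with $\phi(y)\ge\phi(x)$.
\end{lemma}

\begin{proof}
	Let $V_1\coloneqq[n]$.
	For $k=1,\dots,\ell$, give level $k$ to each vertex of $V_k$ that has at most $8L$ edges into $V_k$ in the $k$-th sample, and let $V_{k+1}$ contain the other vertices of $V_k$.
	Give level $\ell$ to any vertex left at the end.

	The set $V_k$ is independent of the $k$-th sample.
	By the Chernoff bound, with high probability the following holds for all $k$.
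	Every vertex of degree at most $4a$ in $Q[V_k]$ receives level $k$, and no vertex of degree above $16a$ in $Q[V_k]$ is removed in step $k$.
	The average degree of $Q[V_k]$ is at most $2a$, so $|V_{k+1}|<|V_k|/2$ whenever $V_k$ is nonempty.
	Thus $V_{\ell+1}$ is empty, and $V_k$ is exactly the set of vertices of level at least $k$.
\end{proof}

\subsection{Compressing Stars}

Suppose that each vertex $v$ selects a set $E_v$ of its incident edges.
We write an edge $vx\in E_v$ as an \emph{arc} $v\to x$, with tail $v$ and head $x$.
Given levels $\phi$ and an integer $h\ge1$, we call the arc $v\to x$ \emph{early} if it is among the $h$ lightest arcs of $E_v$ whose heads have level $\phi(x)$.
Each vertex is the tail of at most $\ell h$ early arcs.

\begin{lemma}[Star compression] \label{lem:compression}
	Let $g,h\ge1$, and suppose that $|E_v|\le g$ for all $v$.
	In two rounds with $O(\log^3n)$-bit messages, the vertices can compute common levels $\phi\colon[n]\to[\ell]$ and publish a set of edges $F$ such that, with high probability:
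	\begin{enumerate}
		\item each vertex is the head of at most $32Lg^2/h$ arcs that are neither early nor covered by $F$;
		\item the head of an arc can tell whether it is early.
	\end{enumerate}
	If $h=1$, then $F$ contains all early arcs, and $O(\log^2n)$-bit messages suffice.
\end{lemma}

\begin{proof}
	A \emph{wedge} is a pair of distinct arcs $v\to x$ and $v\to y$ with the same tail.
	We regard it as a virtual edge $xy$ of weight $\max\{w(vx),w(vy)\}$.
	The wedges form a loopless multigraph on $[n]$.

	In the first round, each vertex draws $\ell+1$ independent samples of its wedges, each of rate $1/g^2$.
	It announces these samples, publishing both edges of every sampled wedge.
	A vertex has at most $g^2/2$ wedges, so with high probability it announces at most $L$ of them.
	Let $Q$ be the multigraph of wedges that are not covered by the virtual edges of the first sample.
	By Lemma~\ref{lem:averaging}, $Q$ is $Lg^2$-sparse with high probability.
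	Everyone can intersect the other $\ell$ samples with $Q$ and apply Lemma~\ref{lem:levels} with $a=Lg^2$.
	This gives levels $\phi$ under which each vertex has at most $16Lg^2$ wedges of $Q$ to its own level.

	In the second round, for each level into which it has an arc, $v$ publishes $L$ independent uniformly random early arcs of that level.
	It also announces the weight of its heaviest early arc of that level, which proves (2).
	For $h=1$, it simply publishes the one early arc of each level.
	The message lengths are as claimed.

	Consider an arc $v\to x$ that is not early.
	There are exactly $h$ early arcs $v\to y$ with $\phi(y)=\phi(x)$.
	They are all lighter than $v\to x$, so each forms with it a wedge of weight $w(vx)$.
	If one of these wedges is outside $Q$, then published edges of weight at most $w(vx)$ connect $x$ to $y$.
	If $v\to y$ is also published, then $vx$ is covered.
	Hence, when at least half of the $h$ wedges are outside $Q$, the arc $v\to x$ stays open with probability at most $2^{-L}$.

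	By a union bound, with high probability every open arc into $x$ that is not early belongs to more than $h/2$ wedges of $Q$ that join $x$ to its own level.
	Different arcs into $x$ have different tails, so they belong to different wedges.
	There are therefore at most $16Lg^2/(h/2)$ such arcs, which proves (1).
\end{proof}

\subsection{Covering Dense Subgraphs through an Anchor}

\begin{lemma} \label{lem:anchor}
	Let $G'$ be a locally known subgraph with maximum degree at most $\Delta$, where $\Delta\ge1$, and set
	\begin{align*}
		\mu\coloneqq240L\bigl(\Delta^{3/4}+L^3\bigr).
	\end{align*}
	In two rounds with $O(\log^3n)$-bit messages, the vertices can publish edges so that, with probability $1-O(n^{-9})$, the open edges of $G'$ form a $\mu$-sparse graph.
\end{lemma}

Set $q\coloneqq200/\mu$ and $g\coloneqq\Delta^{1/4}+L$.
These choices give
\begin{align} \label{eqn:parameters}
	q\Delta\le\frac g6\qquad\text{and}\qquad6Lg^3\le24L\bigl(\Delta^{3/4}+L^3\bigr)=\frac\mu{10}.
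\end{align}
The protocol consists of independent \emph{trials}.
One trial does the following.
\begin{enumerate}
	\item Choose an anchor $S$, a sample of $[n]$ of rate $q$, with public coins.
	\item Let $E_v$ be the set of edges of $G'$ from $v$ to $S$, and apply Lemma~\ref{lem:compression} with $h=1$.
	Call the published set $F_1$.
	\item Publish an independent sample $F_2$ of the edges of $G'$ of rate $1/\Delta$.
\end{enumerate}
By \eqref{eqn:parameters} and the Chernoff bound, with high probability $|E_v|\le g$ for every $v$, and each vertex has at most $L$ edges in $F_2$.
A trial therefore takes two rounds with $O(\log^2n)$-bit messages.

\begin{lemma} \label{lem:trial}
	Fix a subgraph $T\subseteq G'$ with minimum degree at least $\mu$.
	In one trial, the expected number of edges of $T$ not covered by $F_1\cup F_2$ is at most $|E(T)|/2$.
\end{lemma}

\begin{proof}
	Let $U$ be the vertex set of $T$, so $\mu|U|\le2|E(T)|$.
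	For $v\in U$, let $T_v$ consist of the $\lceil\mu/20\rceil$ lightest edges of $T$ at $v$.
	Call $v$ \emph{anchored} if some edge $vx\in T_v$ has $x\in S$ and is covered by $F_1$.
	In this case, fix one such vertex $x$ and denote it by $\alpha(v)\in S\cap U$.
	We bound the open edges of $T$ in four groups.

	\paragraph{The lightest edges.}
	The sets $T_v$ contain at most $\mu|U|/10\le|E(T)|/5$ edges in total.

	\paragraph{Vertices that miss the anchor.}
	For each $v\in U$, the probability that no edge of $T_v$ leads to $S$ is at most $(1-q)^{\mu/20}\le e^{-10}$.
	In expectation, at most $2e^{-10}|E(T)|$ edges of $T$ are incident to such vertices.

	\paragraph{Other vertices that are not anchored.}
	Each of these vertices is the tail of an arc into $S\cap U$ that is not covered by $F_1$.
	When Lemma~\ref{lem:compression} succeeds, there are at most $32Lg^2|S\cap U|$ of them.
	They account for at most $32Lg^2q\Delta|U|$ edges in expectation.

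	\paragraph{The remaining edges.}
	Condition on $S$ and $F_1$.
	Each remaining edge $e=uv$ has two anchored endpoints and is heavier than all edges in $T_u\cup T_v$.
	Thus $F_1$ connects $u$ to $\alpha(u)$, and $v$ to $\alpha(v)$, by edges lighter than $e$.
	Replace $e$ by a virtual edge $\alpha(u)\alpha(v)$ of weight $w(e)$.
	The virtual edges form a multigraph on $S\cap U$, and $F_2$ induces a sample of it of rate $1/\Delta$.

	Each sampled virtual edge expands to a walk in $F_1\cup F_2$ whose edges have no greater weight.
	Hence, if the sampled virtual edges cover the virtual edge of $e$, then $F_1\cup F_2$ covers $e$.
	By Lemma~\ref{lem:averaging}, at most $\Delta|S\cap U|$ edges of this group stay open in expectation.
	Averaging over $S$ gives $q\Delta|U|$.

	\medskip
	By \eqref{eqn:parameters}, the last two groups contribute at most
	\begin{align*}
		\bigl(32Lg^2+1\bigr)q\Delta|U|\le6Lg^3|U|\le\frac{\mu|U|}{10}\le\frac{|E(T)|}5.
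	\end{align*}
	Failures of the high-probability events add $O(n^{-10})|E(T)|$.
	The total is at most $\bigl(2/5+2e^{-10}+O(n^{-10})\bigr)|E(T)|\le|E(T)|/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:anchor}]
	Run $L$ independent trials on $G'$ in parallel, using $O(\log^3n)$ bits per message.
	We reveal the trials one at a time in the analysis.
	Among the edges of $G'$ not covered by the edges published in the first $k$ trials, let $T^{(k)}$ be the largest subgraph of minimum degree at least $\mu$.
	Then $T^{(k+1)}\subseteq T^{(k)}$, and trial $k+1$ leaves every edge of $T^{(k+1)}$ open.
	Since $T^{(k)}$ is independent of trial $k+1$, Lemma~\ref{lem:trial} gives
	\begin{align*}
		\E\bigl[|E(T^{(k+1)})|\bigr]\le\frac12\E\bigl[|E(T^{(k)})|\bigr].
	\end{align*}
	Thus $T^{(L)}$ is empty except with probability $n^22^{-L}$.
	In that case, every nonempty subgraph of the open edges of $G'$ has a vertex of degree below $\mu$.
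	Repeatedly deleting such a vertex shows that these edges form a $\mu$-sparse graph.
\end{proof}

\subsection{Proving the Upper Bound}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
	In the first round, publish $\ell$ independent samples of the open graph, each of rate $L/\lambda$.
	By Lemma~\ref{lem:publish}, this takes $O(\log^3n)$ bits per message.
	Compute levels by Lemma~\ref{lem:levels} with $a=\lambda$.
	Orient each edge of that graph toward its endpoint of higher level, breaking ties by label.
	Every vertex now has at most $16\lambda$ outgoing arcs.

	In the next two rounds, apply Lemma~\ref{lem:compression} to these arcs with $g=16\lambda$ and $h=\lceil\lambda^{6/7}\rceil$.
	The early arcs form an $\ell h$-sparse graph.
	Let $G'$ consist of the arcs that are still open and are not early.
	This graph is known locally, and its maximum degree is at most
	\begin{align*}
		\Delta\coloneqq16\lambda+\frac{32L(16\lambda)^2}h=O\bigl(L\lambda^{8/7}\bigr).
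	\end{align*}

	In the last two rounds, apply Lemma~\ref{lem:anchor} to $G'$.
	Every edge that is still open is an early arc or an open edge of $G'$.
	The open graph is therefore $\lambda'$-sparse, where
	\begin{align*}
		\lambda'=\ell h+240L\bigl(\Delta^{3/4}+L^3\bigr)=O\bigl(L^{7/4}\lambda^{6/7}+L^4\bigr).
	\end{align*}
	For large $n$ and $\lambda\ge L^{30}$, we have $\lambda'\le L^2\lambda^{6/7}\le\lambda^{6/7+1/15}\le\lambda^{13/14}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
	Let $\beta\coloneqq b/(C_1\log n)$, where the constant $C_1$ is large enough that Lemma~\ref{lem:publish} with $a=\beta$ uses at most $b$ bits per message.
	For sufficiently large $C$, we have $\beta\ge L^2$ and $\beta\ge\sqrt b$, and the messages of Lemma~\ref{lem:phase} fit in $b$ bits.

	Initially, the open graph is $\lambda$-sparse with $\lambda=n$.
	While $\lambda\ge\beta^{15}$, apply Lemma~\ref{lem:phase} and replace $\lambda$ by $\lambda^{13/14}$.
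	The lemma applies because $\beta^{15}\ge L^{30}$.
	This takes $O\bigl(\log(\log n/\log b)\bigr)$ phases.

	Next, while $\lambda>\beta$, publish a sample of the open graph of rate $\beta/\lambda$ by Lemma~\ref{lem:publish}.
	By Lemma~\ref{lem:averaging}, the open graph becomes $(L\lambda/\beta)$-sparse, so we may replace $\lambda$ by $\lambda/\sqrt\beta$.
	After at most $28$ such rounds we have $\lambda\le\beta$, and one more round publishes all open edges.
	The published edges now cover the input graph, so their MSF is the required output.
	A union bound over the phases and the final rounds bounds the failure probability by $1/n$.
\end{proof}

\paragraph{Choice of parameters and the exponent $6/7$.}
Ignoring logarithmic factors, the first use of star compression sets aside $h$ arcs per vertex and leaves maximum degree $\Delta=\lambda^2/h$.
The anchor step then leaves a $\Delta^{3/4}$-sparse graph.
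Equating $h$ with $(\lambda^2/h)^{3/4}$ gives $h=\lambda^{6/7}$.
We have not optimized this exponent or the exponent $5$ in Lemma~\ref{lem:elimination}, since they affect only the constant factors in the number of rounds.

\begin{thebibliography}{BMN+11}

\bibitem[AGM12]{AGM12}
K.~J. Ahn, S.~Guha, and A.~McGregor.
Analyzing graph structure via linear measurements.
In \emph{SODA}, 2012.

\bibitem[AKO20]{AKO20}
S.~Assadi, G.~Kol, and R.~Oshman.
Lower bounds for distributed sketching of maximal matchings and maximal independent sets.
In \emph{PODC}, 2020.

\bibitem[AKZ22]{AKZ22}
S.~Assadi, G.~Kol, and Z.~Zhang.
Rounds vs communication tradeoffs for maximal independent sets.
In \emph{FOCS}, 2022.

\bibitem[AKZ24]{AKZ24}
S.~Assadi, G.~Kol, and Z.~Zhang.
Optimal multi-pass lower bounds for MST in dynamic streams.
In \emph{STOC}, 2024.

\bibitem[BE10]{BE10}
L.~Barenboim and M.~Elkin.
Sublogarithmic distributed MIS algorithm for sparse graphs using Nash-Williams decomposition.
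\emph{Distributed Computing}, 22, 2010.

\bibitem[BMN+11]{BMNRST11}
F.~Becker, M.~Matamala, N.~Nisse, I.~Rapaport, K.~Suchan, and I.~Todinca.
Adding a referee to an interconnection network: What can(not) be computed in one round.
In \emph{IPDPS}, 2011.

\bibitem[CCY26]{CCY26}
Yanyu Chen, Yu Chen, and Mingji Yang.
A tight superlinear lower bound on the sketching dimension of weighted spectral sparsification.
arXiv:2611.32524, 2026.

\bibitem[DKO14]{DKO14}
A.~Drucker, F.~Kuhn, and R.~Oshman.
On the power of the congested clique model.
In \emph{PODC}, 2014.

\bibitem[GP16]{GP16}
M.~Ghaffari and M.~Parter.
MST in log-star rounds of congested clique.
In \emph{PODC}, 2016.

\bibitem[HPP+15]{HPPSS15}
J.~W. Hegeman, G.~Pandurangan, S.~V. Pemmaraju, V.~B. Sardeshmukh, and M.~Scquizzato.
Toward optimal bounds in the congested clique: Graph connectivity and MST.
In \emph{PODC}, 2015.

\bibitem[JN18a]{JN18a}
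T.~Jurdzi\'nski and K.~Nowicki.
MST in $O(1)$ rounds of congested clique.
In \emph{SODA}, 2018.

\bibitem[JN18b]{JN18b}
T.~Jurdzi\'nski and K.~Nowicki.
Connectivity and minimum cut approximation in the broadcast congested clique.
In \emph{SIROCCO}, 2018.

\bibitem[KKT95]{KKT95}
D.~R. Karger, P.~N. Klein, and R.~E. Tarjan.
A randomized linear-time algorithm to find minimum spanning trees.
\emph{Journal of the ACM}, 42(2), 1995.

\bibitem[LPPP05]{LPPP05}
Z.~Lotker, B.~Patt-Shamir, E.~Pavlov, and D.~Peleg.
Minimum-weight spanning tree construction in $O(\log\log n)$ communication rounds.
\emph{SIAM Journal on Computing}, 35(1), 2005.

\bibitem[MNSW98]{MNSW98}
P.~B. Miltersen, N.~Nisan, S.~Safra, and A.~Wigderson.
On data structures and asymmetric communication complexity.
\emph{Journal of Computer and System Sciences}, 57(1), 1998.

\bibitem[MT16]{MT16}
P.~Montealegre and I.~Todinca.
Brief announcement: Deterministic graph connectivity in the broadcast congested clique.
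In \emph{PODC}, 2016.

\bibitem[New91]{New91}
I.~Newman.
Private vs.\ common random bits in communication complexity.
\emph{Information Processing Letters}, 39(2), 1991.

\bibitem[Now21]{Now21}
K.~Nowicki.
A deterministic algorithm for the MST problem in constant rounds of congested clique.
In \emph{STOC}, 2021.

\bibitem[NY19]{NY19}
J.~Nelson and H.~Yu.
Optimal lower bounds for distributed and streaming spanning forest computation.
In \emph{SODA}, 2019.

\bibitem[PP20]{PP20}
S.~Pai and S.~V. Pemmaraju.
Connectivity lower bounds in broadcast congested clique.
In \emph{FSTTCS}, 2020.

\bibitem[SV08]{SV08}
P.~Sen and S.~Venkatesh.
Lower bounds for predecessor searching in the cell probe model.
\emph{Journal of Computer and System Sciences}, 74(3), 2008.

\end{thebibliography}

\end{document}
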